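\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,OT1]{fontenc}
\def\SH{\mbox{\fontencoding{OT2}\selectfont\char88}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\CC{{\mathcal C}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\PP{{\mathcal P}}
\def\Sel{{\rm Sel}}
\def\loc{{\rm loc}}
\def\ord{{\rm ord}}
\def\disc{{\rm disc}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A positive proportion of elliptic curves and hyperelliptic
Jacobians over any number field have rank $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this article we prove that over an arbitrary number field, a positive
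proportion of all elliptic curves, ordered by height, have rank $0$. We
prove the same for the Jacobians of hyperelliptic curves of any genus
with a rational Weierstrass point. Over a totally real field in which $5$
is unramified, we show moreover that a positive proportion of elliptic
curves satisfy the rank part of the Birch and Swinnerton-Dyer conjecture
and have finite Tate--Shafarevich group. The proofs start from the known
average sizes of Selmer groups. The main new ingredient is an inequality
satisfied by the $2$-Selmer groups of sixteen suitably chosen quadratic
twists of a single curve.

To state the results, fix a number field $K$ and an integer $g\geq1$. A
hyperelliptic curve of genus $g$ over $K$ with a marked rational
Weierstrass point $\infty$ has an equation
\begin{equation}\label{eqcurve}
C_f:\ y^2=f(x)=x^{2g+1}+c_2x^{2g-1}+c_3x^{2g-2}+\cdots+c_{2g+1}
\end{equation}
with $f\in K[x]$ separable. The polynomial $f$ is unique up to the action
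$\lambda\cdot(c_i)=(\lambda^{2i}c_i)$ of $\lambda\in K^\times$. We call
these curves {\it odd hyperelliptic curves}; for $g=1$ they are the
elliptic curves over $K$. With absolute values normalized so that the
product formula holds, put
$$
H_v(f)=\begin{cases}
\max_i|c_i|_v^{1/(2i)}&\text{if $v$ is archimedean,}\\
\min\{|\lambda|_v:\lambda\in K_v^\times,\ |c_i|_v\leq|\lambda|_v^{2i}
\text{ for all }i\}&\text{if $v$ is finite.}
\end{cases}
$$
The {\it height} $H(C_f)=\prod_vH_v(f)$ depends only on the marked curve.
Densities are always taken with respect to $H$, and ``a positive
proportion'' means a set of positive lower density.

Half of all elliptic curves over $K$ are expected to have rank $0$. For
$K=\Q$, Bhargava and Shankar proved that a positive proportion do
\cite{BS3}, and then that at least $20.62\%$ do \cite{BS5}. For general
$K$, the average rank was shown to be bounded by Shankar \cite{Sh}, and
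Bhargava, Shankar, and Wang \cite{BSW2} have recently extended the Selmer
group averages known over $\Q$ to global fields. These averages show that
most elliptic curves over $K$ have rank at most $1$, but do not by
themselves produce curves of rank $0$. Infinitely many curves of rank $0$
over every number field were found by Mazur and Rubin \cite{MR}. Much more
is now known in families of twists (see Smith \cite{Sm}) and in other
special families (see Zywina \cite{Zy}). All of these families have
density zero. We prove:

\begin{theorem}\label{thell}
Let $K$ be any number field. When elliptic curves $E$ over $K$ are ordered
by height, a positive proportion satisfy $E(K)=0$, and in particular have
rank $0$.
\end{theorem}

Over $\Q$, the Birch and Swinnerton-Dyer rank conjecture is known for a
positive proportion of elliptic curves \cite{BS3}, and indeed for a
majority \cite{BSZ}. We obtain the first of these statements over totally
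real fields, under one condition.

\begin{theorem}\label{thbsd}
Let $K$ be a totally real field in which $5$ is unramified. When elliptic
curves $E$ over $K$ are ordered by height, a positive proportion are
modular, satisfy $L(E/K,1)\neq0$, and have $E(K)$ and $\SH(E/K)$ finite.
\end{theorem}

Theorem~\ref{thell} is the case $g=1$ of the following theorem, in which
we also allow congruence conditions on the coefficients $c_i$ (see \S2 for
the precise definition).

\begin{theorem}\label{thhyp}
Let $K$ be any number field and let $g\geq1$. In any nonempty family of
odd hyperelliptic curves of genus $g$ over $K$ defined by finitely many
congruence conditions, a positive proportion of the curves have a Jacobian
$J$ with $\Sel_2(J/K)=0$ and $J(K)=0$.
\end{theorem}

Over $\Q$, Poonen and Stoll \cite{PS} (for $g\geq3$) and Romano and Thorne
\cite{RT} (for $g=2$) used Chabauty's method to show that a positive
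proportion of odd hyperelliptic curves have only one rational point.
Theorem~\ref{thhyp} gives this over every number field, and determines all
points of degree up to $2g$.

\begin{corollary}\label{corpoints}
Let $K$ be any number field and let $g\geq1$. For a positive proportion of
odd hyperelliptic curves $C$ of genus $g$ over $K$, every closed point of
$C$ of degree at most $2g$, other than $\infty$, is the pullback of a
closed point of $\P^1$ under $x$. In particular, these curves satisfy
$C(K)=\{\infty\}$.
\end{corollary}

The proportions that our proofs give are small, and depend on $K$ and $g$.
We prove nothing about curves of rank $1$. The condition on $5$ in
Theorem~\ref{thbsd} comes from a theorem of Wan \cite{Wan} that we quote.

Let us explain the proofs. The method of Bhargava and Shankar
\cite{BS3,BS5}, which builds on work of Wong \cite{Wo}, is to find a
family in which twisting by $-1$ reverses the root number. By the
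$p$-parity theorem of Dokchitser and Dokchitser \cite{DD1}, half of the
curves in such a family have $p$-Selmer group of even dimension. For
$p=3$ or $5$, these groups cannot all be nontrivial, since the average
size $p+1$ is smaller than $(p+p^2)/2$. We follow the same plan of playing
a Selmer average against a relation among twists.

Over a general number field, however, we do not have the $p$-parity
theorem for odd $p$, and in genus $g\geq3$ we have no Selmer average for
odd $p$. We therefore work with $p=2$. Here the change of parity under
twisting is known, by work of Kramer \cite{Kr} and Yu \cite{Yu}, and the
average size is at most $3$, by work of Bhargava and Gross \cite{BG} over
$\Q$ and by \cite{BSW2} in general. But $3=(2+4)/2$. Thus even exact
equidistribution of parity leaves open the possibility that half of the
Selmer groups have order $2$ and the other half have order $4$.

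To exclude this possibility we compare the Selmer groups themselves, in
the manner of Mazur and Rubin \cite{MR} and Klagsbrun, Mazur, and Rubin
\cite{KMR}. We use a prime $w$ at which the curve has a split node of a
certain kind. The local Selmer condition at $w$ has order $4$, and the
local conditions of the three nontrivial local twists meet it in its three
different subgroups of order $2$. Two such primes give sixteen twists. We
show that if none of their Selmer groups is trivial, then a certain
weighted mean of their orders is at least $3.2$. As each twist ranges over
a congruence family, this mean has average at most $3$. Hence one of the
sixteen groups must often be trivial. No equidistribution of Selmer
elements is needed.

Section 2 collects the counting results that we quote, and adapts them to
finite sets of twists. Section 3 computes local Selmer conditions, and
Section 4 proves the inequality for sixteen twists. We deduce
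Theorems~\ref{thell} and \ref{thhyp} and Corollary~\ref{corpoints} in
Section 5, and we prove Theorem~\ref{thbsd} in Section 6.

\section{Congruence families and their quadratic twists}

Let $\CC$ be the set of isomorphism classes of odd hyperelliptic curves of
genus $g$ over $K$. For $\FF\subset\CC$, let $\FF(X)$ be the set of curves
in $\FF$ of height at most $X$. We write $\Sel_n(C)$ for the $n$-Selmer
group over $K$ of the Jacobian of $C$.

Let $v$ be a finite place, with ring of integers $\O_v\subset K_v$ and
residue field of order $Nv$. Let $V_v\subset K_v^{2g}$ be the set of
separable polynomials over $K_v$ of the shape \eqref{eqcurve}. Call
$f\in V_v$ {\it minimal} if $H_v(f)=1$. Minimal polynomials have
coefficients in $\O_v$, and every $K_v^\times$-orbit contains one. For
$C\in\CC$, put $\Delta_v(C)=\ord_v\disc(f)$, where $f$ is a minimal
polynomial defining $C$ over $K_v$.

A {\it congruence condition} at $v$ is a set $\Sigma_v=K_v^\times\cdot U$,
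where $U\subset V_v$ is nonempty, compact, and open. Its {\it mass}
$\mu_v(\Sigma_v)>0$ is the proportion, for Haar measure on $\O_v^{2g}$, of
minimal polynomials that lie in $\Sigma_v$. A {\it congruence family} is
the set of all $C_f\in\CC$ such that $f\in\Sigma_v$ for each $v$ in a
given finite set of finite places. Every nonempty open
$K_v^\times$-stable subset of $V_v$ contains a congruence condition. When
we {\it impose} a nonempty open condition at $v$, we mean that we choose a
congruence condition inside it.

We use the following two theorems.

\begin{theorem}[Bhargava--Shankar--Wang \cite{BSW2}]\label{thavg}
Let $\FF$ be a congruence family, defined by conditions $\Sigma_v$.
\begin{itemize}
\item[{\rm(a)}] We have $\#\CC(X)\sim cX^{2g(2g+3)}$ for some $c>0$, and
$\FF$ has density $\mu(\FF)=\prod_v\mu_v(\Sigma_v)$ in $\CC$.
\item[{\rm(b)}] The average of $\#\Sel_2(C)$ over $C\in\FF(X)$ is at most
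$3+o(1)$ as $X\to\infty$.
\item[{\rm(c)}] If $g=1$, the average of $\#\Sel_5(C)$ over $C\in\FF(X)$
is at most $6+o(1)$.
\end{itemize}
\end{theorem}

For $K=\Q$, parts (b) and (c) are in \cite{BG} and \cite{BS5}. The second
theorem is the tail estimate in the squarefree sieve for $\disc(f)$. It
goes back to Bhargava, Shankar, and Wang \cite{BSW1} over $\Q$. Over
number fields it is the case of type $A_{2g}$ in the work of Oller
\cite{Ol}; see also \cite{BSW2}. Theorems~\ref{thell} and \ref{thbsd}
require it only for $g=1$.

\begin{theorem}\label{thtail}
Let $\epsilon(M)$ be the upper density of the set of $C\in\CC$ such that
$\Delta_v(C)\geq2$ for some $v$ with $Nv>M$. Then $\epsilon(M)\to0$ as
$M\to\infty$.
\end{theorem}

For $d\in K^\times$, the {\it quadratic twist} of $C=C_f$ by $d$ is
$C^d=C_{f^d}$, where $f^d(x)=d^{2g+1}f(x/d)$ has coefficients $d^ic_i$. We
use the same notation over $K_v$. If $d$ is a square in $K_v$, then $f$
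and $f^d$ lie in the same $K_v^\times$-orbit. Given a finite set $S$ of
places, we say that $C$ is {\it $S$-squarefree} if $\Delta_v(C)\leq1$ for
all finite $v\notin S$.

\begin{proposition}\label{propfam}
Let $\FF$ be a congruence family and $D\subset K^\times$ a finite set. Let
$S$ be a finite set of places containing the archimedean places, the
places at which $\FF$ has a condition, and the places at which some
$d\in D$ is not a unit. Then there is a congruence family $\GG\subset\FF$
with the following properties.
\begin{itemize}
\item[{\rm(a)}] The curves that are not $S$-squarefree have upper density
at most $1/32$ in $\GG$.
\item[{\rm(b)}] For each $d\in D$, the average of $\#\Sel_2(C^d)$ over
$C\in\GG(X)$ is at most $3+o(1)$. If $g=1$, that of $\#\Sel_5(C^d)$ is at
most $6+o(1)$.
\item[{\rm(c)}] Let $\PP\subset\CC$. If a positive proportion of $C\in\GG$
have $C^d\in\PP$ for some $d\in D$, then $\PP$ has positive lower density.
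\end{itemize}
\end{proposition}

\begin{proof}
The ratio $H_v(f^d)/H_v(f)$ equals $|d|_v^{1/2}$ if $v$ is archimedean or
$v\notin S$. For finite $v\in S$ it is a locally constant
$K_v^\times$-invariant function on $V_v$. By adding or shrinking
conditions at these places, we obtain a congruence family
$\FF_0\subset\FF$ and constants $h_d>0$ such that
\begin{equation}\label{eqheight}
H(C^d)=h_dH(C)\qquad\text{for all }C\in\FF_0,\ d\in D.
\end{equation}

The inequality $\Delta_v\leq1$ is a congruence condition at $v$. It is
nonempty, since one of $x^{2g+1}-1$ and $x^{2g+1}-x$ is separable modulo
$v$. Let $\FF_M\subset\FF_0$ be obtained by adding this condition at all
$v\notin S$ with $Nv\leq M$. Choose $M_0$ with $\epsilon(M_0)\leq1/2$. For
$M>M_0$, the conditions at the places with $M_0<Nv\leq M$ define a family
of density at least $1/2$, so Theorem~\ref{thavg}(a) gives
$\mu(\FF_M)\geq\mu(\FF_{M_0})/2$. Now choose $M>M_0$ with
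$\epsilon(M)\leq\mu(\FF_{M_0})/64$, and set $\GG=\FF_M$. Then (a) holds.

Twisting by $d$ is a bijection from $\GG$ onto a congruence family
$\GG^d$. By \eqref{eqheight}, it carries $\GG(X)$ onto $\GG^d(h_dX)$. Thus
(b) follows from Theorem~\ref{thavg} applied to $\GG^d$.

In (c), there is $\delta>0$ such that for all large $X$, at least
$\delta\,\#\CC(X)$ curves in $\GG(X)$ have a twist by an element of $D$ in
$\PP$. With $h=\max h_d$, it follows that
$\#\PP(hX)\geq\delta\,\#\CC(X)/\#D$. Since $\#\CC(hX)\ll\#\CC(X)$, this
proves (c).
\end{proof}

\section{Local conditions for the $2$-Selmer groups of twists}

We begin by recalling $2$-descent on the Jacobian $J$ of $C=C_f$; see
\cite{Sc} and \cite[\S4]{St}. Let $k$ be $K$ or one of its completions,
and let $k[\theta]=k[x]/(f)$. Then
\begin{equation}\label{eqh1}
H^1(k,J[2])=\ker\bigl(N:k[\theta]^\times/k[\theta]^{\times2}\to
k^\times/k^{\times2}\bigr).
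\end{equation}
The roots of $f^d$ are $d$ times those of $f$, and this identifies the
$2$-torsion of the Jacobian $J^d$ of $C^d$ with $J[2]$. Let
$$L_v(C^d)\subset H^1(K_v,J[2])$$
be the image of $J^d(K_v)/2J^d(K_v)$ under the Kummer map. It depends only
on $C$ and the class of $d$ in $K_v^\times/K_v^{\times2}$. The group
$\Sel_2(C^d)$ consists of the classes in $H^1(K,J[2])$ whose localization
at every place $v$ lies in $L_v(C^d)$.

In terms of \eqref{eqh1}, the Kummer map sends the class of
$(x_0,y_0)-\infty$ on $C^d$ to $x_0-d\theta$. If $y_0=0$, the component of
$x_0-d\theta$ that vanishes is to be replaced by $(f^d)'(x_0)$. For finite
$v\nmid2$, we have two standard facts:
\begin{itemize}
\item[(L1)] If $f$ has $m$ irreducible factors over $K_v$, then
$\#L_v(C^d)=\#J[2](K_v)=2^{m-1}$ for every $d$.
\item[(L2)] If $\Delta_v(C^d)\leq1$, then $L_v(C^d)$ is the unramified
subgroup of $H^1(K_v,J[2])$.
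\end{itemize}

The following congruence is due to Kramer \cite{Kr} for $g=1$, and to Yu
\cite{Yu} for odd hyperelliptic curves of any genus. The latter proof uses
the quadratic forms of Poonen and Rains \cite{PR} and the method of
\cite{KMR}; see also Morgan \cite{Mo}.

\begin{theorem}\label{thparity}
For $C\in\CC$ and $d\in K^\times$, we have
$$
\dim_{\F_2}\Sel_2(C^d)-\dim_{\F_2}\Sel_2(C)\equiv
\sum_v\dim_{\F_2}\frac{L_v(C)}{L_v(C)\cap L_v(C^d)}\pmod2.
$$
\end{theorem}

Now let $w\nmid2$ be a finite place such that $-1$ is a square in $K_w$.
Put $G_w=K_w^\times/K_w^{\times2}$, a group of order $4$. We say that $C$
is {\it special at $w$} if
\begin{itemize}
\item $L_w(C^d)$ has order $4$ for every $d\in K_w^\times$, and
\item there is an isomorphism $L_w(C)\cong G_w$ that carries
$L_w(C)\cap L_w(C^d)$ to $\{1,d\}$ for every nonsquare $d\in K_w^\times$.
\end{itemize}

\begin{lemma}\label{lemspecial}
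There is a congruence condition at $w$ all of whose curves are special
at $w$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer and $u$ a nonsquare unit of $K_w$. Translating
$x$ changes neither the curve nor the Kummer maps. It therefore suffices
to treat all monic polynomials $f$ sufficiently close to
$$x(x-\pi^3)\bigl((x+1)^{2g-1}-\pi\bigr).$$
Such a polynomial factors over $\O_w$ as $f=(x-a)(x-b)h(x)$, where $h$ is
irreducible of odd degree, $e=a-b$ has valuation $3$, and
$h(a)\equiv1\pmod\pi$. By (L1), each $L_w(C^d)$ has order $4$.

Let $k'=K_w[x]/(h)$. As $[k':K_w]$ is odd, the norm map
$k'^\times/k'^{\times2}\to G_w$ is surjective. Both groups have order $4$,
so it is bijective. Hence the components at $\theta=a$ and $\theta=b$
identify the group \eqref{eqh1} with $G_w\times G_w$.

For $t\in\{\pi,u\pi,\pi^2,u\pi^2\}$, put $x_0=a+t$. Both $(x_0-b)/t$ and
$h(x_0)$ are congruent to $1$ modulo $\pi$, and so are squares. Thus
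$f(x_0)$ is a square, and $x_0$ is the abscissa of a point of $C(K_w)$
with Kummer image $(t,t)$. It follows that $L_w(C)$ is the diagonal, which
we identify with $G_w$.

Since $-1$, $h(a)$, and $h(b)$ are squares, the points $(da,0)$ and
$(db,0)$ of $C^d$ have Kummer images $(e,de)$ and $(de,e)$. Their product
is $(d,d)$. If $d$ is not a square, then $(e,de)$ is not in the diagonal,
and therefore $L_w(C)\cap L_w(C^d)=\{(1,1),(d,d)\}$.
\end{proof}

\section{An inequality for sixteen twists}

In this section we fix two distinct places $w,w'$ as in \S3, a curve
$C\in\CC$ that is special at both, and elements
$d_{\alpha,\beta}\in K^\times$ having class $\alpha$ in $G_w$ and class
$\beta$ in $G_{w'}$, one for each pair
$(\alpha,\beta)\in G_w\times G_{w'}$. We assume that
\begin{equation}\label{eqsame}
L_v(C^{d_{\alpha,\beta}})=L_v(C)\qquad
\text{for all $\alpha,\beta$ and all }v\neq w,w'.
\end{equation}
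Write $R(\alpha,\beta)=\Sel_2(C^{d_{\alpha,\beta}})$. These are sixteen
subgroups of $H^1(K,J[2])$. As $C$ is special at $w$ and $w'$,
localization gives homomorphisms
$$\loc_w:R(1,\beta)\to G_w,\qquad\loc_{w'}:R(\alpha,1)\to G_{w'}.$$

\begin{lemma}\label{lemstep}
Let $\alpha\neq1$, and let $\beta$ be arbitrary. If
$\loc_w(R(1,\beta))\subset\{1,\alpha\}$, then $R(\alpha,\beta)$ contains
$R(1,\beta)$ with index $2$. Otherwise, $R(\alpha,\beta)$ is contained in
$R(1,\beta)$ with index $2$. The same holds with the roles of $w$ and $w'$
exchanged.
\end{lemma}

\begin{proof}
The two groups are defined by the same local conditions away from $w$. At
$w$, their conditions have order $4$ and meet in $\{1,\alpha\}$. Hence
$$R(1,\beta)\cap R(\alpha,\beta)
=\{\xi\in R(1,\beta):\loc_w(\xi)\in\{1,\alpha\}\}$$
has index at most $2$ in each of the two groups. By
Theorem~\ref{thparity}, their dimensions have opposite parities. So one of
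the two indices is $1$ and the other is $2$, and the lemma follows.
\end{proof}

By the {\it $w$-star} with center $R(1,\beta)$ we mean this group together
with its three {\it leaves} $R(\alpha,\beta)$, $\alpha\neq1$. Similarly,
the {\it $w'$-star} with center $R(\alpha,1)$ has leaves
$R(\alpha,\beta)$, $\beta\neq1$. The {\it weight} of a star is the order
of its center plus the mean of the orders of its three leaves.

\begin{lemma}\label{lemstar}
Consider a $w$-star with center $R$, none of whose four groups is trivial.
\begin{itemize}
\item[{\rm(a)}] If $\#R=2$, then $\loc_w$ is trivial on $R$, every leaf
contains $R$ with index $2$, and the weight is $6$.
\item[{\rm(b)}] If $\#R=4$ and $\loc_w$ is injective on $R$, then every
leaf is a subgroup of $R$ of order $2$, and the weight is $6$.
\item[{\rm(c)}] In all other cases, the weight is at least $8$.
\end{itemize}
The same holds for $w'$-stars.
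\end{lemma}

\begin{proof}
Suppose $\#R=2$. Since no leaf is trivial, Lemma~\ref{lemstep} shows that
$\loc_w(R)$ lies in all three subgroups $\{1,\alpha\}$, and that every
leaf contains $R$ with index $2$. This gives (a). In (b), the image
$\loc_w(R)$ lies in none of these subgroups, and Lemma~\ref{lemstep}
applies again. If $\#R=4$ and $\loc_w$ is not injective on $R$, then
$\loc_w(R)$ lies in some $\{1,\alpha\}$. One leaf then has order $8$, and
the weight is at least $4+(8+2+2)/3=8$. The case $\#R\geq8$ is clear.
\end{proof}

Let $\Phi(C)$ be the total weight of five stars: the $w$-star with center
$R(1,1)$, and the four $w'$-stars. Explicitly,
\begin{equation}\label{eqphi}
\Phi(C)=\#R(1,1)+\frac13\sum_{\alpha\neq1}\#R(\alpha,1)
+\sum_{\alpha\in G_w}\Bigl(\#R(\alpha,1)
+\frac13\sum_{\beta\neq1}\#R(\alpha,\beta)\Bigr).
\end{equation}
The coefficients in \eqref{eqphi} are positive and add up to $10$.

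\begin{proposition}\label{propkey}
If none of the sixteen groups $R(\alpha,\beta)$ is trivial, then
$\Phi(C)\geq32$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemstar}, each of the five stars has weight $6$ or weight at
least $8$. Suppose that all five have weight $6$. Then $R(1,1)$ has order
$2$ or $4$. Fix $\alpha\neq1$.

Assume first that $\#R(1,1)=2$. We apply Lemma~\ref{lemstar}(a) to the two
stars with center $R(1,1)$. It shows that $R(\alpha,1)$ has order $4$ and
contains $R(1,1)$, and that $\loc_{w'}$ is trivial on $R(1,1)$. So
$\loc_{w'}$ is not injective on $R(\alpha,1)$. The $w'$-star with center
$R(\alpha,1)$ therefore has weight at least $8$, a contradiction.

Assume next that $\#R(1,1)=4$. Both stars with center $R(1,1)$ are then as
in Lemma~\ref{lemstar}(b). So $R(\alpha,1)$ is a subgroup of $R(1,1)$ of
order $2$, and $\loc_{w'}$ is injective on it. This contradicts
Lemma~\ref{lemstar}(a) for the $w'$-star with center $R(\alpha,1)$.

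Hence $\Phi(C)\geq4\cdot6+8=32$.
\end{proof}

\section{A positive proportion of Jacobians have rank $0$}

We now construct a family of curves to which Proposition~\ref{propkey}
applies, and average over it.

\begin{proof}[Proof of Theorems \ref{thell} and \ref{thhyp}]
Let $\FF$ be the given congruence family. We first remove odd torsion.
Choose two places $v_1,v_2$ at which $\FF$ has no condition, with distinct
odd residue characteristics. At each of them, impose that $C$ be a
ramified quadratic twist of a curve with $\Delta_{v_i}=0$. If $\ell$ is an
odd prime, then one of the $v_i$ does not divide $\ell$, and some element
of its inertia group acts on $J[\ell]$ as $-1$. After shrinking $\FF$, we
may thus assume that $J(K)$ has no nontrivial point of odd order for
$C\in\FF$. For such curves, $\Sel_2(C)=0$ implies $J(K)=0$. It remains to
show that
$$\PP=\{C\in\FF:\Sel_2(C)=0\}$$
has positive lower density.

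Let $S_0$ consist of the archimedean places, the places above $2$, and the
places at which $\FF$ has a condition. Choose distinct places
$w,w'\notin S_0$ at which $-1$ is a square. By weak approximation, for
each $(\alpha,\beta)\in G_w\times G_{w'}$ there is an element
$d_{\alpha,\beta}\in K^\times$ that has class $\alpha$ at $w$, has class
$\beta$ at $w'$, and is a square at every place of $S_0$. Let $D$ be the
set of these sixteen elements. Twisting by any $d\in D$ preserves $\FF$.

Let $S_1$ be the set of places outside $S_0\cup\{w,w'\}$ at which some
$d\in D$ is not a unit, and put $S=S_0\cup S_1\cup\{w,w'\}$. Define a
congruence family $\FF'\subset\FF$ by imposing that
\begin{itemize}
\item $C$ be special at $w$ and $w'$, as allowed by
Lemma~\ref{lemspecial};
\item $f$ be irreducible over $K_v$ for each $v\in S_1$. This holds near
$x^{2g+1}-\pi_v$, where $\pi_v$ is a uniformizer.
\end{itemize}
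Let $\GG\subset\FF'$ be the family that Proposition~\ref{propfam} attaches
to $\FF'$, $D$, and $S$.

We check that every $S$-squarefree curve $C\in\GG$ satisfies
\eqref{eqsame}. Let $d\in D$. If $v\in S_0$, then $d$ is a square in
$K_v$, so $L_v(C^d)=L_v(C)$. If $v\in S_1$, both groups are trivial by
(L1). If $v\notin S$, then $d$ is a unit at $v$, so
$\Delta_v(C^d)=\Delta_v(C)\leq1$, and the two groups agree by (L2).

Formula \eqref{eqphi} defines $\Phi(C)$ for all $C\in\GG$. By
Proposition~\ref{propfam}(b), the average of $\Phi$ over $\GG(X)$ is at
most $30+o(1)$. The curves with $\Phi(C)\geq32$ therefore have upper
density at most $15/16$ in $\GG$. By Proposition~\ref{propfam}(a), the
$S$-squarefree curves with $\Phi(C)<32$ have lower density at least
$$1-\frac{15}{16}-\frac1{32}=\frac1{32}$$
in $\GG$. By Proposition~\ref{propkey}, each of these curves has a twist
$C^d$, with $d\in D$, that lies in $\PP$. Proposition~\ref{propfam}(c) now
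shows that $\PP$ has positive lower density. This proves
Theorem~\ref{thhyp}, and hence Theorem~\ref{thell}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corpoints}]
Suppose $J(K)=0$, and let $P\neq\infty$ be a closed point of $C$ of degree
$n\leq2g$. Then $P-n\infty$ is the divisor of a function
$a(x)+b(x)y$ with $a,b\in K[x]$. The functions $x$ and $y$ have poles of
orders $2$ and $2g+1$ at $\infty$, so $b=0$. Thus $P$ is the pullback of
the divisor of zeros of $a(x)$, which must be a single closed point of
$\P^1$. The corollary now follows from Theorem~\ref{thhyp}.
\end{proof}

\section{The Birch and Swinnerton-Dyer conjecture over totally real
fields}

In this section $g=1$ and $K$ is totally real. To pass from Selmer groups
to $L$-values we need the prime $5$ in place of $2$. We write $W(E/K)$ for
the global root number, and $j(E)$ for the $j$-invariant. We quote the
following results.

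\begin{theorem}\label{thquoted}
Let $E$ be an elliptic curve over a totally real field $K$. Assume that
$E$ has multiplicative reduction at some place, and that the image of the
Galois representation on $E[5]$ contains $\SL_2(\F_5)$.
\begin{itemize}
\item[{\rm(a)}] {\rm(Freitas--Le Hung--Siksek \cite{FLS})} The curve $E$
is modular.
\item[{\rm(b)}] {\rm(Nekov\'a\v r \cite{Ne}; see also \cite{DD2})} The
$\Z_5$-corank of $\Sel_{5^\infty}(E)$ is even if and only if $W(E/K)=1$.
\item[{\rm(c)}] {\rm(Wan \cite{Wan})} Suppose that $5$ is unramified in
$K$, that $E$ has good ordinary reduction at all places above $5$, and
that $5\nmid\ord_v\,j(E)$ whenever $\ord_v\,j(E)<0$. If
$\Sel_{5^\infty}(E)$ is finite, then $L(E/K,1)\neq0$.
\item[{\rm(d)}] {\rm(Kolyvagin--Logachev \cite{KL}, Zhang \cite{Zh})} If
$L(E/K,1)\neq0$, then $E(K)$ and $\SH(E/K)$ are finite.
\end{itemize}
\end{theorem}

Part (c) is a special case of Wan's theorem for Hilbert modular forms of
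parallel weight $2$ and trivial character. Its hypotheses are met as
follows. Since $5$ is unramified, we have $[K(\mu_5):K]=4$, the Galois
image is $\GL_2(\F_5)$, and the two characters occurring in $E[5]$ at a
place above $5$ are distinct. The condition on $j(E)$ makes the Tate
module a minimally ramified modular lift of $E[5]$. The place of
multiplicative reduction supplies a local component that is not a
principal series.

We obtain curves of root number $1$ from the next lemma. The device of
computing a root number over a biquadratic field, in which most places
split, is taken from Dokchitser and Dokchitser \cite{DD3}.

\begin{lemma}\label{lemroot}
Let $w\nmid2$ be a place at which $E$ has split multiplicative reduction,
and let $d_1,d_2\in K^\times$ generate $K_w^\times/K_w^{\times2}$. Suppose
that $E$ has good reduction at every finite place other than $w$ that
ramifies in $M=K(\sqrt{d_1},\sqrt{d_2})$. Then at least one of $E$,
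$E^{d_1}$, $E^{d_2}$, $E^{d_1d_2}$ has root number $1$.
\end{lemma}

\begin{proof}
The product of the four root numbers is $W(E/M)$, which is the product of
the local root numbers of $E$ over the places of $M$. If a place $v$ of
$K$ is archimedean or unramified in $M$, its decomposition group has order
at most $2$. There are then two or four places above $v$, all with the
same local root number, and together they contribute $1$. Places of good
reduction contribute $1$. There is just one place above $w$. The reduction
there is split multiplicative, so it contributes $-1$. Hence $W(E/M)=-1$,
and the four root numbers cannot all be $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thbsd}]
The curve $E_0:y^2=x^3+1$ has good supersingular reduction above $5$. As
$5$ is unramified in $K$, an inertia group above $5$ acts on $E_0[5]$
through a cyclic group of order $24$ \cite[Proposition~12]{Se}. By the
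Chebotarev density theorem, there is a place $v_1\nmid30$ whose Frobenius
acts irreducibly on $E_0[5]$. Choose two further places $v_0,w\nmid30$.
Let $S_0$ consist of $v_0$, $v_1$, the archimedean places, and the places
above $2$ and $5$.

Choose $d_1,d_2\in K^\times$ that are squares at all places of $S_0$ and
generate $K_w^\times/K_w^{\times2}$, and put $D=\{1,d_1,d_2,d_1d_2\}$. Let
$S_1$ be the set of places outside $S_0\cup\{w\}$ at which $d_1$ or $d_2$
is not a unit, and put $S=S_0\cup S_1\cup\{w\}$. Define a congruence
family $\FF$ by imposing that $E$ have
\begin{itemize}
\item good ordinary reduction above $5$, and integral $j$-invariant above
$2$;
\item split multiplicative reduction, with $\ord_v\,j(E)=-1$, at $v=v_0$
and $v=w$;
\item good reduction, isomorphic to that of $E_0$, at $v_1$;
\item good reduction at each place of $S_1$.
\end{itemize}
Each of these conditions is open and nonempty. Let $\GG\subset\FF$ be
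given by Proposition~\ref{propfam}.

Let $E\in\GG$ and $d\in D$. The curves $E^d$ and $E$ are isomorphic at
every place of $S_0$. The Galois image on $E^d[5]$ is therefore
irreducible, by the condition at $v_1$, and contains an element of order
$5$, by the theory of the Tate curve at $v_0$. So it contains
$\SL_2(\F_5)$ \cite[Proposition~15]{Se}. Thus Theorem~\ref{thquoted}
applies to $E^d$, and $E^d(K)[5]=0$. Since the Cassels--Tate pairing is
alternating \cite{Ca}, the dimension of $\Sel_5(E^d)$ has the same parity
as the corank of $\Sel_{5^\infty}(E^d)$.

By Lemma~\ref{lemroot} and Theorem~\ref{thquoted}(b), at least one of the
four groups $\Sel_5(E^d)$ has even dimension. If none of them is trivial,
it follows that
$$\sum_{d\in D}\#\Sel_5(E^d)\geq25+3\cdot5=40.$$
By Proposition~\ref{propfam}(b), this sum has average at most $24+o(1)$
over $\GG(X)$. Using Proposition~\ref{propfam}(a), we conclude that the
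$S$-squarefree curves $E$ with $\Sel_5(E^d)=0$ for some $d\in D$ have
lower density at least
$$1-\frac{24}{40}-\frac1{32}>\frac13$$
in $\GG$.

Take such a curve $E$ and such a $d$. We have $j(E^d)=j(E)$, and
$\ord_v\,j(E)\geq-1$ at every finite place $v$. Indeed, for $v\in S$ this
holds by the definition of $\FF$, and for $v\notin S$ we have
$\ord_v\,j(E)\geq-\Delta_v(E)\geq-1$. Moreover, $E^d$ has good ordinary
reduction above $5$, and $\Sel_{5^\infty}(E^d)=0$. Parts (a), (c), and (d)
of Theorem~\ref{thquoted} now show that $E^d$ is modular, that
$L(E^d/K,1)\neq0$, and that $E^d(K)$ and $\SH(E^d/K)$ are finite. By
Proposition~\ref{propfam}(c), the curves with these properties have
positive lower density.
\end{proof}

\end{document}
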